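\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\let\epsilon=\varepsilon
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\emm}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\poly}{\mathrm{poly}}
\DeclareMathOperator{\Var}{Var}

\title{Random-Cluster Sampling on Sparse Random Graphs without Large $q$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study sampling and approximate counting for the ferromagnetic Potts and random-cluster models on the Erd\H{o}s--R\'enyi graph $\G(n,d/n)$. The known algorithms that cover all temperatures need $d$ to be large and $q$ to be large in terms of $d$.

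We remove the second requirement. There is an absolute constant $d_0$ such that, for all $d\ge d_0$ and all real $q\ge3$, both problems can be solved in polynomial time at every temperature. We also remove the first requirement at almost every temperature: for every $d>0$ and every real $q>2$, both problems can be solved in polynomial time outside a closed set of temperatures of measure zero.

The proofs pass to a two-spin system and show that the disagreements between two samples form small clusters. For general $d$, we deduce this from a smoothness property of the limiting free energy, and we construct an annealing path that preserves the property.
\end{abstract}

\section{Introduction}

At low temperatures, spin systems develop long-range order, and the usual tools for approximate sampling stop working. For the ferromagnetic Potts model with $q\ge3$ colours, approximate counting is \#BIS-hard on general graphs~\cite{GJ}, so random graphs have become a standard test case. Among these, $\G(n,d/n)$ is particularly awkward. Its degrees are unbounded, its small sets need not expand, and its phases have no explicit description.

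The random-cluster (RC) model on a graph $G=(V,E)$ has real parameters $q,\beta>0$. It assigns to each $F\subseteq E$ the probability
\[
\pi_G(F)=q^{c(F)}(\emm^\beta-1)^{|F|}/Z_G,
\]
where $c(F)$ counts the components of $(V,F)$ and the normalising constant $Z_G$ is the partition function. For integer $q$, giving each component a uniformly random colour produces a sample from the Potts model.

We say that a randomised algorithm \emph{solves} a distribution given by weights if, on input $\epsilon\in(0,1)$, it outputs a sample within TV-distance $\epsilon$ of the distribution, and also a number which, with probability at least $3/4$, is within a factor $1\pm\epsilon$ of the sum of the weights. Real arithmetic has unit cost.

Galanis, Goldberg and Smolarova~\cite[Theorem 1]{GGS} proved that $\pi_G$ can be solved in polynomial time on $\G(n,d/n)$ at all temperatures, provided that $d$ is large and $q$ is at least roughly $\exp(\Omega(d\log d))$. Our first theorem replaces the latter condition by $q\ge3$.

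\begin{theorem}\label{thm:one}
For every $q_0>2$ there is $d_0$ such that, for all reals $d\ge d_0$ and $q\ge q_0$, there is an algorithm with the following property. W.h.p.\ over $G\sim\G(n,d/n)$, simultaneously for all $\beta>0$, it solves $\pi_G$ in time $\poly(n,1/\epsilon)$. The polynomial does not depend on $\beta$.
\end{theorem}

The case $q=2$ is tractable on all graphs~\cite{JS,GuoJ}. So Theorem~\ref{thm:one} with $q_0=3$ completes the picture for all ferromagnetic Potts models once $d$ exceeds an absolute constant. Our second theorem makes no assumption on $d$.

\begin{theorem}\label{thm:two}
For all reals $d>0$ and $q>2$, there is a closed subset $\mathcal N$ of $(0,\infty)$, of Lebesgue measure zero, such that the following holds for every $\beta\in(0,\infty)\setminus\mathcal N$. There is an algorithm which, w.h.p.\ over $G\sim\G(n,d/n)$, solves $\pi_G$ in time $\poly(n,1/\epsilon)$.
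\end{theorem}

The set $\mathcal N$ contains only temperatures at which the free energy of an associated two-spin system is singular in the external field (Definition~\ref{def:smooth}). We do not treat these temperatures for small $d$. The algorithm of Theorem~\ref{thm:two} uses finitely many constants that depend on $(d,q,\beta)$; we prove that they exist but do not compute them. In both theorems, the exponent of the running time depends on the fixed parameters and is large.

\subsection{Discussion and Further Related Work}

Chen, Galanis, Goldberg, Mifsud, Smolarova and Zhang~\cite{CGGMSZ} reduced the sampling time of~\cite{GGS} to $O(n^{1+\delta})$ for integer $q$. They too assume that $d$ is large and that $q$ is large in terms of $d$. Our results enlarge the range of parameters and do not compete with their running time. For general $d$ and $q$, Blanca and Gheissari~\cite{BG} obtained fast sampling on $\G(n,d/n)$ at high temperatures, up to the tree uniqueness threshold. On arbitrary graphs with $O(n)$ edges, the algorithm of Liu and Yin~\cite{LY} takes time $\exp(\widetilde O(n^{1/3}))$.

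More is known for random regular graphs. Helmuth, Jenssen and Perkins~\cite{HJP} covered all temperatures for large $q$. Galanis and \v{S}tefankovi\v{c}~\cite{GS} recently covered all degrees $d\ge3$, all real $q>2$ and all temperatures. They showed that if the disagreements of two independent samples split into small components, then a weak Poincar\'e inequality holds, and this can be combined with annealing as in Huang, Mohanty, Rajaraman and Wu~\cite{HMRW}. We use their principle; Lemma~\ref{lem:anneal} is a version of it. In~\cite{GS} the disagreements are analysed through planted models. Our main task is to control them on $\G(n,d/n)$ without such a model.

\subsection{Overview: disagreements without planting}

We first pass to the two-spin system that Bencs, Borb\'enyi and Csikv\'ari~\cite{BBC} used to approximate $Z_G$ within a factor $\emm^{o(n)}$ on locally treelike graphs. A switching argument shows that on $\G(n,d/n)$ the loss is only polynomial, at every temperature.

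We then bound the disagreement clusters of two samples. Deleting an edge of a cluster from the graph changes the joint probability of the graph and the samples in a controlled way. As a result, if the clusters contain few paths of some fixed length, then their sizes have exponential tails. For large $d$, this criterion, a mean-field computation and a Peierls bound give Theorem~\ref{thm:one}.

For general $d$, the criterion holds whenever the limiting free energy grows at most quadratically in the external field, and we prove this for almost every $\beta$. Annealing in $\beta$ might cross a phase transition, so we use a different path. We gradually replace the edges of $G$ by independent random fields, whose law is chosen to preserve the quadratic bound. The algorithm follows this path backwards from a product measure.

\section{Proof Outline of Theorems~\ref{thm:one} and~\ref{thm:two}}

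Throughout, $q>2$ and $a=\emm^\beta-1$. We write $\pi=\pi_G$, and $e(S)$ for the number of edges inside $S\subseteq V$. We use the FKG inequality, Holley's criterion, and the standard facts that $\pi$ is stochastically increasing in $a$ and dominates percolation with parameter $a/(q+a)$; see~\cite[Chapters 2 and 3]{Grimmett}.

\subsection{Graph properties}

The following routine facts are proved in Appendix~\ref{app:graph}.

\begin{lemma}\label{lem:graph}
For every $d>0$, the graph $G\sim\G(n,d/n)$ satisfies (G1) and (G2) w.h.p. For $d$ large, it also satisfies (G3) and (G4) w.h.p.
\begin{enumerate}[(G1)]
\item $|E|=dn/2+o(n)$, and for each $s$ there are at most $n^3\emm^sd^{s-1}$ subtrees with $s$ vertices.
\item For fixed $K$, only $o(n)$ vertices are within distance $K$ of a cycle of length at most $K$. Moreover $\sum_vP_K(v)^2\le A_Kn$ for a constant $A_K$, where $P_K(v)$ counts the paths from $v$ with at most $K$ vertices.
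\item $\big|e(S)-d|S|^2/(2n)\big|\le2\sqrt d\,n$ for all $S\subseteq V$.
\item Every connected set $U$ with $\log n\le|U|\le n/200$ has $e(U)\le d|U|/100$, and at least $0.99d|U|$ edges leave it.
\end{enumerate}
\end{lemma}

\subsection{Reduction to two spins}\label{sec:reduction}

For $x,y\in[0,1]$, let
\[
\psi(x,y)=1+a\,g(x,y),\qquad g(x,y)=\tfrac1q+\tfrac q{q-1}\big(x-\tfrac1q\big)\big(y-\tfrac1q\big).
\]
Thus $\psi(1,1)=1+a$, $\psi(0,0)=1+\frac a{q-1}$, $\psi(0,1)=1$ and $1\le\psi\le\emm^\beta$. Identify a set $S\subseteq V$ with its indicator vector $x$. The two-spin system of~\cite{BBC} is
\begin{equation}\label{eq:mu}
\mu(S)=\frac{W(S)}Y,\qquad W(S)=(q-1)^{n-|S|}\prod_{uv\in E}\psi(x_u,x_v),\qquad Y=\sum_SW(S).
\end{equation}

Given $S\sim\mu$, form $F$ by keeping each edge $uv$ independently with probability $1-1/\psi(x_u,x_v)$. Expanding the product in~\eqref{eq:mu} shows that $F$ has law
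\[
\tilde\pi(F)=\frac{a^{|F|}}Y\prod_C\big(1+(q-1)^{|V(C)|-|E(C)|}\big),
\]
where $C$ runs over the components of $(V,F)$. It also shows that, given $F$, the components lie in $S$ independently, with
\begin{equation}\label{eq:colour}
\P(V(C)\subseteq S\mid F)=\big(1+(q-1)^{|V(C)|-|E(C)|}\big)^{-1}\ge1/q,
\end{equation}
and equality holds for trees. Let $N(F)$ be the number of components that contain a cycle. A tree contributes $q$ to the product defining $\tilde\pi$, and any other component contributes between $1$ and $2$. Hence
\begin{equation}\label{eq:ratio}
1\le\frac{Z_G\,\pi(F)}{Y\tilde\pi(F)}\le q^{N(F)}.
\end{equation}
The next lemma is proved in Appendix~\ref{app:rest}.

\begin{lemma}\label{lem:cycles}
There is $K=K(q)$ such that, for all $d>0$, all large $n$ and all $a>0$, with probability at least $1-n^{-3}$ over $G\sim\G(n,d/n)$ we have $\E_\pi q^{N(F)}\le n^K$.
\end{lemma}

\begin{observation}\label{obs:reweight}
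Suppose that the weights of $\pi$ are those of a distribution $\pi'$ multiplied by an efficiently computable function $r\ge1$ with $\E_\pi r\le M$. If $\pi'$ can be solved in time $\poly(n,1/\epsilon)$, then $\pi$ can be solved in time $\poly(n,M,1/\epsilon)$.
\end{observation}
\begin{proof}
We have $\pi(r>M/\epsilon)\le\epsilon$. Draw $F\sim\pi'$, reject it if $r(F)>M/\epsilon$, and otherwise accept it with probability $\epsilon r(F)/M$. An accepted sample has law $\pi(\cdot\mid r\le M/\epsilon)$. The acceptance rate equals $\frac\epsilon M\pi(r\le M/\epsilon)$ times the ratio of the two partition functions. It is therefore at least $\epsilon(1-\epsilon)/M$, and estimating it gives that ratio.
\end{proof}

By~\eqref{eq:ratio}, Lemma~\ref{lem:cycles} and Observation~\ref{obs:reweight}, it is enough to solve $\mu$.

\subsection{Clusters and annealing}\label{sec:clusters}

All the spin systems that we sample live on spanning subgraphs of $G$ and have weights
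\begin{equation}\label{eq:general}
W(S)=\emm^{\beta_1e(S)+\beta_0e(V\setminus S)}\prod_vw_v(x_v),\qquad\beta_0,\beta_1\ge0,\quad w_v>0.
\end{equation}
Put $J=\beta_0+\beta_1$. Then $W(S)=W(\emptyset)\exp(Je(S)+\sum_{v\in S}h_v)$ for suitable reals $h_v$.

We use the two-copy representation of Chayes, Machta and Redner~\cite{CMR}. Fix a cut-off $\sigma\in[0,2n]$, and draw $(S,T)$ with probability proportional to $W(S)W(T)\one\{|S|+|T|\le\sigma\}$. Form $\Phi$ by keeping each edge inside $S\setminus T$ or inside $T\setminus S$ with probability $p=1-\emm^{-J}$. Let $\Pi$ be the law of $(S,T,\Phi)$. The components of $(S\triangle T,\Phi)$ are called \emph{clusters}, and $D$ denotes the size of the largest one.

The quantity $e(S)+e(T)-e(S\setminus T)-e(T\setminus S)$ depends only on $S\cap T$ and $S\cup T$. So $\Pi(S,T,\Phi)$ equals $(\emm^J-1)^{|\Phi|}$ times a function of these two sets. In particular, $\Pi$ is invariant under \emph{swapping} a cluster $C$, that is, replacing $(S,T)$ by $(S\triangle C,T\triangle C)$.

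\begin{definition}
A distribution $\rho$ on subsets of $V$ is \emph{$(M,c)$-tame} if, for some $\Pi$ as above, the law of $(S,T)$ is within TV-distance $M\emm^{-cn}$ of $\rho\otimes\rho$, and $\E_\Pi\emm^{cD}\le M$.
\end{definition}

The following lemma is a variant of the argument of~\cite{GS,HMRW}. Its proof is in Appendix~\ref{app:rest}.

\begin{lemma}\label{lem:anneal}
Fix $c>0$ and let $G$ satisfy (G1). Let $\rho_0,\dots,\rho_r$ be distributions with efficiently computable weights, where $r\le M$ and $\rho_0$ is a product measure. Suppose that, for each $i\ge1$, we have $\rho_{i-1}\le M\rho_i$ pointwise and $\rho_i$ is $(M,c)$-tame. Then $\rho_r$ can be solved in time $\poly(n,M,1/\epsilon)$.
\end{lemma}

\subsection{Phases and proof of Theorem~\ref{thm:one}}

Consider~\eqref{eq:general} on $G$ with $w_v(x)=\emm^{hx}$, and set
\[
\kappa=d(\beta_0+\beta_1),\qquad\omega=\tfrac d2(\beta_1-\beta_0)+h.
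\]
The \emph{lower phase} consists of the sets with $|S|<n/2$ and the \emph{upper phase} of those with $|S|>n/2$. The sets of size exactly $n/2$ may be put in either phase. Complementing $S$ exchanges the phases, preserves $\kappa$ and negates $\omega$. The next proposition is proved in Section~\ref{sec:phases}.

\begin{proposition}\label{prop:phases}
For every $\gamma>0$ there are $\zeta\in(0,\frac\gamma{4+\gamma})$ and $d_0$ such that, for each $d\ge d_0$, the following holds for some $c>0$, uniformly in $\beta_0,\beta_1,h$.
\begin{enumerate}[(1)]
\item If $\omega\ge\zeta\max(\kappa,1)$ and $G$ satisfies (G3), then the lower phase has probability at most $\emm^{-cn}$.
\item Suppose that $\omega\le-\gamma$, or that $\kappa\ge4+\gamma$ and $\omega\le\zeta\kappa$. The probability that $G$ satisfies (G1), (G3) and (G4), but the distribution conditioned on the lower phase is not $(n^6,c)$-tame, is $O(n^{-5})$.
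\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
We first use Observation~\ref{obs:reweight} to reduce to $O(n\log n)$ values of $a$.
\begin{itemize}
\item If $a\le n^{-2}$, compare with the product weights $q^{n-|F|}a^{|F|}$. Here $r\le q^{|F|}$ and $\pi(F)\le a^{|F|}$, so $\E_\pi r\le(1+qa)^{|E|}=O(1)$.
\item If $a\ge n^2$, compare with $q^{c(E)}a^{|F|}$. Here $r\le q^{|E\setminus F|}$ and $\pi(F)\le(q/a)^{|E\setminus F|}$, so $\E_\pi r\le(1+q^2/a)^{|E|}=O(1)$.
\item Otherwise, round $a$ down to an integer power of $\emm^{1/n}$. Here $r\le\emm^{|E|/n}=O(1)$.
\end{itemize}
W.h.p.\ the bound of Lemma~\ref{lem:cycles} holds at all the rounded values. It remains to solve $\mu$ at these values.

For $\mu$ we have $\beta_1=\beta$, $\beta_0=\log(1+\frac a{q-1})\ge\frac\beta{q-1}$ and $h=-\log(q-1)$. Hence
\[
\omega\le\frac{\kappa(q-2)}{2q}-\log(q-1).
\]
The function $\log(q-1)-2(q-2)/q$ vanishes at $q=2$ and has derivative $\frac{(q-2)^2}{q^2(q-1)}$. Let $2\gamma>0$ be its value at $q_0$. Then $\kappa\le4+\gamma$ implies $\omega\le-\gamma$. Consequently each phase falls under part (1) or part (2) of Proposition~\ref{prop:phases}, after complementing in the case of the upper phase.

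We discard a phase that falls under part (1). If $\epsilon=O(\emm^{-cn})$, we use exhaustive enumeration instead.

For a phase that falls under part (2), decrease $h$ in steps of $1/n$ until $h\le-\beta_1n-\log(2n)$. This takes $O(n^2\log n)$ steps and preserves the hypothesis of part (2). Consecutive conditioned distributions are within a factor $\emm$ of each other, and the last one gives probability at least $1/2$ to $\emptyset$. By a union bound over $O(n^3\log^2n)$ parameter values, w.h.p.\ all these distributions are $(n^6,c)$-tame. Lemma~\ref{lem:anneal}, applied to the reversed sequence with $\rho_0$ the point mass at $\emptyset$, solves the phase.

Finally, we add the estimates for the remaining phases, and we sample a phase in proportion to its estimate. Here the failure probability of the estimates is first reduced by taking medians.
\end{proof}

\subsection{Smoothness and proof of Theorem~\ref{thm:two}}

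An \emph{instance} is a graph on $V$ together with a collection of \emph{stubs}. A stub at $v$ has a label $z\in[0,1]$, and it multiplies the weight in~\eqref{eq:mu} by $\psi(x_v,z)$. For an instance with weights $W$, put $Y(h)=\sum_SW(S)\emm^{h|S|}$.

An \emph{ensemble} is a pair $(t,\Lambda)$, where $t\ge0$ and $\Lambda$ is a measure on $[0,1]$ of mass at most $d-t$. A sample from it has graph $\G(n,t/n)$, and the labels of the stubs at each vertex form an independent Poisson process of intensity $\Lambda$. Thus $\mu$ corresponds to the ensemble $(d,0)$. The next lemma is proved in Appendix~\ref{app:rest}.

\begin{lemma}\label{lem:limit}
For every ensemble and every real $h$, the limit $\phi(h)=\lim_n\frac1n\E\log Y(h)$ exists. The convergence is uniform over ensembles and bounded $h$. For each $\epsilon>0$, we have $|\frac1n\log Y(h)-\phi(h)|\le\epsilon$ with probability $1-\emm^{-\Omega(n)}$.
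\end{lemma}

\begin{definition}\label{def:smooth}
Let $L\ge1$ and $\eta\ge0$. An ensemble is \emph{$(L,\eta)$-smooth} if, for some $m$,
\[
\phi(h)\le\phi(0)+mh+Lh^2+\eta\qquad\text{for all real }h.
\]
\end{definition}

Theorem~\ref{thm:two} rests on three propositions, proved in Sections~\ref{sec:smoothtame}, \ref{sec:path} and~\ref{sec:ae} respectively. In the first two, the constants $\eta,L_1,\eta_0$ depend on $\beta$ only through an upper bound on it.

\begin{proposition}\label{prop:tame}
For every $L$ there are $\eta,c>0$ and a property $\mathcal T$, which holds w.h.p.\ for $G\sim\G(n,d/n)$, such that the following holds. Take a sample from an $(L,\eta)$-smooth ensemble, coupled so that its graph is a subgraph of $G$, and define $\Pi$ with $\sigma=2n$. Then $\E[\one_{\mathcal T}\,\E_\Pi\emm^{cD}]=O(n)$, uniformly over such ensembles.
\end{proposition}

\begin{proposition}\label{prop:path}
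For every $L$ there is $L_1$, and for every $\eta_1>0$ there is then $\eta_0>0$, such that the following holds. If $(d,0)$ is $(L,\eta_0)$-smooth, then there is a step function $s\mapsto\nu_s$ on $[0,d]$, whose values are finitely supported probability measures on $[0,1]$, such that $(t,\int_t^d\nu_s\,\mathrm ds)$ is $(L_1,\eta_1)$-smooth for all $t\in[0,d]$.
\end{proposition}

\begin{proposition}\label{prop:ae}
For almost every $\beta>0$, the ensemble $(d,0)$ is $(L,0)$-smooth for some $L$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Take $\beta^*$ and $L$ as in Proposition~\ref{prop:ae}. Take $L_1$ from Proposition~\ref{prop:path}, then $\eta_1$ from Proposition~\ref{prop:tame} applied to $L_1$, and then $\eta_0$. The function $\phi$ is continuous in $\beta$, uniformly in $h$. So $(d,0)$ is $(L,\eta_0)$-smooth for all $\beta$ in an open interval around $\beta^*$. Let $\mathcal N$ be the complement of the union of these intervals. It is closed and null.

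Fix $\beta\notin\mathcal N$ and the corresponding step function $\nu_s$. The algorithm gives each edge of $G$ a uniform time in $[0,d]$. At each vertex it places stubs at the times of a rate-one Poisson process on $[0,d]$, and a stub at time $s$ gets a label drawn from $\nu_s$. The edges with time at most $t$ and the stubs with time greater than $t$ form a sample from $(t,\int_t^d\nu_s\,\mathrm ds)$. For $t=di/n$, let $\rho_i$ be the Gibbs distribution of this instance and $\Pi_i$ its two-copy law. Then $\rho_0$ is a product measure and $\rho_n=\mu$.

Let $X_i$ count the edges and stubs with time in $(d(i-1)/n,di/n]$. Then $\rho_{i-1}\le\emm^{\beta X_i}\rho_i$ and $\E\emm^{\beta X_i}=O(1)$. By Proposition~\ref{prop:tame}, the sum
\[
\Xi=\sum_{i=1}^n\big(\emm^{\beta X_i}+\E_{\Pi_i}\emm^{cD}\big)
\]
satisfies $\E[\one_{\mathcal T}\Xi]=O(n^2)$. So w.h.p.\ $G$ satisfies $\E[\Xi\mid G]\le n^3$. For such $G$ and any $\epsilon$, with probability at least $1-\epsilon$ over the algorithm's choices, the hypotheses of Lemma~\ref{lem:anneal} hold with $M=n^3/\epsilon$. This solves $\mu$, and hence $\pi$ by Section~\ref{sec:reduction}.
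\end{proof}

\section{Small disagreement clusters}

\subsection{A finite-size criterion}

The moment bound in the next proof follows the tree-graph method of Aizenman and Newman~\cite{AN}. An edge-deletion inequality takes the place of independence. Paths are counted as sequences of vertices.

\begin{lemma}\label{lem:criterion}
Consider~\eqref{eq:general} on $\G(n,t/n)$, with vertex weights independent of the graph and a fixed cut-off $\sigma$. Let $\lambda\ge t(\emm^J-1)/(1-t/n)$, let $r\ge1$ be an integer and let $\xi\in(0,1)$. Let $\mathcal A$ be the event that each of $S\setminus T$ and $T\setminus S$ contains at most $(1-\xi)n/\lambda$ paths of $\Phi$ with $r$ vertices. Then
\[
\E\,\E_\Pi[\one_{\mathcal A}\,\emm^{cD}]\le2n,
\]
where $c>0$ depends only on $r$, $\xi$ and an upper bound on $\lambda$.
\end{lemma}
\begin{proof}
Write $\P$ and $\E$ for the joint law of the instance and $(S,T,\Phi)$. Delete an edge $e\in\Phi$ from both $\Phi$ and the graph. This divides the probability of the graph by $t/(n-t)$ and the weight of the triple by $\emm^Jp=\emm^J-1$. It does not increase the normalising constant of $\Pi$, because $\beta_0,\beta_1\ge0$. Summing over instances gives
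\begin{equation}\label{eq:delete}
\P(S,T,\Phi)\le\frac\lambda n\,\P(S,T,\Phi\setminus\{e\})\qquad\text{for all }e\in\Phi.
\end{equation}
Note that $\mathcal A$ is preserved when edges of $\Phi$ are deleted.

Fix $j\ge1$. We count tuples $(v_0,\dots,v_j)$ of vertices in a common cluster. Given such a tuple, grow a subtree of $\Phi$ from $v_0$. At step $i$, join $v_i$ to the current tree by a path of $\ell_i\ge0$ new vertices, and record the position in the tree where it attaches. If $\ell_i=0$, record the position of $v_i$. For given lengths there are at most $s^j$ choices of positions, where $s=1+\sum_i\ell_i$. The lengths, the positions and the vertices of the tree determine the tuple.

Cut the $i$th path into $\lfloor\ell_i/r\rfloor$ pieces with $r$ vertices, followed by fewer than $r$ single vertices. Each piece is attached to the earlier part of the tree by one edge. Apply~\eqref{eq:delete} to all of these attaching edges, which gives a factor $\lambda/n$ per piece, and then sum over the pieces.

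There are at most $n$ choices for $v_0$ and for each single vertex. Every piece lies in the same one of $S\setminus T$ and $T\setminus S$ as $v_0$. So on $\mathcal A$ there are at most $(1-\xi)n/\lambda$ choices for each $r$-vertex piece. Therefore
\[
\E[\one_{\mathcal A}D^j]\le n\sum_{\ell_1,\dots,\ell_j\ge0}s^j\prod_{i=1}^j\max(1,\lambda)^r(1-\xi)^{\lfloor\ell_i/r\rfloor}.
\]
Define $b>0$ by $\emm^{-2br}=1-\xi$. Using $s^j\le j!\,b^{-j}\emm^{bs}$ and summing the geometric series, the right-hand side is at most $nA^jj!$ for a constant $A$. Take $c=1/(2A)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:phases}}\label{sec:phases}

Let $\mathsf H$ be the binary entropy and
\[
f(\alpha)=\mathsf H(\alpha)+\tfrac\kappa2\big(\alpha-\tfrac12\big)^2+\omega\big(\alpha-\tfrac12\big).
\]
By (G3), every $S$ with $|S|=\alpha n$ satisfies
\begin{equation}\label{eq:meanfield}
\tfrac1n\log W(S)=\mathrm{const}+f(\alpha)-\mathsf H(\alpha)\pm2\kappa/\sqrt d.
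\end{equation}
Put $\Sigma=1+\kappa+|\omega|$. The function $f/\Sigma$ depends continuously on the bounded vector $(1,\kappa,\omega)/\Sigma$. We take closures of parameter regions in these coordinates, and call a point \emph{infinite} if its first coordinate is zero. After division by $\Sigma$, the error in~\eqref{eq:meanfield} is at most $2/\sqrt d$. So any uniform gap in the values of $f/\Sigma$ gives, for large $d$, an exponentially small ratio between the total weights of the corresponding set sizes.

On the closure of the region in part (1), the coordinate $\omega/\Sigma$ is positive, so every maximiser of $f/\Sigma$ exceeds $1/2$. Compactness gives a uniform gap, and part (1) follows.

\medskip\noindent\textbf{The sizes of $S$ and $T$.}
Let $\mathcal R$ be the closure of $\{\omega\le-\gamma\}\cup\{\kappa\ge4+\gamma,\ \omega\le0\}$. At a finite point of $\mathcal R$, the derivative $f'$ is strictly convex on $(0,1/2]$, tends to $+\infty$ at $0$, and is negative just to the left of $1/2$. Hence $f$ has a unique maximiser $\alpha^*$ on $[0,1/2]$. It satisfies $\alpha^*<1/2$ and $f''(\alpha^*)<0$, which means that
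\begin{equation}\label{eq:stable}
\kappa\alpha^*(1-\alpha^*)<1.
\end{equation}
At an infinite point, the unique maximiser on $[0,1/2]$ is $\alpha^*=0$. So $\alpha^*$ is continuous on $\mathcal R$, and $\alpha^*\le1/2-\tau$ for some $\tau>0$. Since $\omega\le0$, the only other possible maximiser on $[0,1]$ is $1-\alpha^*$. Thus $(\alpha^*,\alpha^*)$ is the unique maximiser of $(f(\alpha)+f(\alpha'))/\Sigma$ both on $[0,1/2]^2$ and on $\{\alpha+\alpha'\le1-\tau\}$.

Let $\rho$ be the distribution conditioned on the lower phase, and take $\sigma=(1-\tau)n$. If $0<\omega\le\zeta\kappa$, define $\alpha^*$ with $\omega$ replaced by $0$; this changes $f$ by at most $\zeta\kappa$. Fix $\epsilon\in(0,\tau/2)$. By compactness, if $\zeta$ is small and $d$ is large, then
\begin{equation}\label{eq:sizes}
|S|,|T|\in[(\alpha^*-\epsilon)n,(\alpha^*+\epsilon)n]
\end{equation}
with probability $1-\emm^{-\Omega(n)}$, under both $\Pi$ and $\rho\otimes\rho$. The two laws of $(S,T)$ agree when conditioned on~\eqref{eq:sizes}, so their TV-distance is $\emm^{-\Omega(n)}$.

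It remains to bound $\E_\Pi\emm^{cD}$. Since $D\le n$, events of probability $\emm^{-\Omega(n)}$ contribute $O(1)$ when $c$ is small. Choose $K\ge1$, depending only on $\gamma$, such that $\kappa\ge K$ implies $\alpha^*\le1/400$ and $\kappa\emm^{2-\kappa/4}\le1/2$.

\medskip\noindent\textbf{Case 1: $\kappa\le K$.}
Here $\alpha^*\to0$ as $\omega\to-\infty$. So~\eqref{eq:stable} and compactness give $\kappa\alpha^*(1-\alpha^*)\le1-2\xi$ for some $\xi=\xi(\gamma)>0$. By~\eqref{eq:meanfield}, given $|S|$ and $|T|$, the law of $(S,T)$ is within a factor $\emm^{8Kn/\sqrt d}$ of uniform. For large $d$, the hypergeometric tail bound and~\eqref{eq:sizes} give, with probability $1-\emm^{-\Omega(n)}$,
\[
|S\setminus T|,\ |T\setminus S|\le\big(\alpha^*(1-\alpha^*)+3\epsilon\big)n.
\]
Since $J\le K/d$, we may take $\lambda=(1+\epsilon)\kappa$ in Lemma~\ref{lem:criterion}. For small $\epsilon$, the displayed bound implies the event $\mathcal A$ with $r=1$. The lemma and Markov's inequality over $G$ finish this case.

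\medskip\noindent\textbf{Case 2: $\kappa\ge K$.}
We may work with $\rho\otimes\rho$, and by symmetry with the clusters inside $S$. Form $B$ by keeping every edge inside $S$ with probability $p$, coupled so that each of these clusters lies in a component of $(S,B)$. The pair $(S,B)$ has weight $(\emm^J-1)^{|B|}\prod_{v\in S}\emm^{h_v}$, which factorises over components. Removing a component keeps $S$ in the lower phase. Summing over the connected edge sets on $U$, we get
\[
\P(U\text{ is the vertex set of a component})\le\frac{W(U)}{W(\emptyset)}\,p^{|U|-1}\,\#\{\text{spanning trees of }G[U]\}.
\]
If $U$ is connected, $\log n\le|U|\le n/200$ and $\zeta\le1/5$, then (G4) gives
\[
\frac1{|U|}\log\frac{W(U)}{W(\emptyset)}\le\frac{d\beta_1}{100}-0.99d\beta_0+h=\frac\kappa{100}-\frac\kappa2+\omega\le-\frac\kappa4.
\]
By (G1) and $dp\le\kappa$, a component of a given size $s$ in this range exists with probability at most $n^3(\kappa\emm^{1-\kappa/4})^s\le n^3(2\emm)^{-s}$. Larger components are excluded by~\eqref{eq:sizes} when $\epsilon\le1/400$. Hence $\E_\Pi\emm^{cD}=O(n^3)$ for small $c\le1$. \qed

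\subsection{Proof of Proposition~\ref{prop:tame}}\label{sec:smoothtame}

Take $\lambda=2d(\emm^{2\beta}-1)$, which is allowed in Lemma~\ref{lem:criterion} since $J\le2\beta$. Let $R=\lceil38L\lambda\rceil$. Choose $h>0$ with $19LhA_R\le1$, where $A_R$ is from (G2), and set $\eta=h^2$. Let $\mathcal T$ be the property that $\sum_vP_R(v)^2\le A_Rn$ and that at most $hn$ vertices are within distance $1/h$ of a cycle of length at most $1/h$.

Swap invariance gives
\[
\E_\Pi\prod_C\cosh(h|C|)=\E_\Pi\emm^{h(|S|-|T|)}=\frac{Y(h)Y(-h)}{Y(0)^2},
\]
where the product is over clusters. By smoothness and Lemma~\ref{lem:limit}, the right-hand side is at most $\exp((2L+3)h^2n)$ with probability $1-\emm^{-\Omega(n)}$. By Markov's inequality, $\sum_C\log\cosh(h|C|)\le6Lh^2n$ with joint probability $1-\emm^{-\Omega(n)}$. Since $\log\cosh x\ge\frac13\min(x^2,x)$ for $x\ge0$, this implies
\begin{equation}\label{eq:susceptibility}
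\sum_{|C|\le1/h}|C|^2\le18Ln,\qquad\sum_{|C|>1/h}|C|\le18Lhn.
\end{equation}

Assume~\eqref{eq:susceptibility} and $\mathcal T$. The clusters that are trees with at most $1/h$ vertices contain at most $18Ln$ paths in total. The other clusters cover at most $19Lhn$ vertices. By Cauchy--Schwarz, they contain at most $\sqrt{19LhA_R}\,n\le n$ paths with at most $R$ vertices. So, for some $r\le R$, the number of $r$-vertex paths in the clusters is at most $19Ln/R\le n/(2\lambda)$.

Now sum the bound of Lemma~\ref{lem:criterion}, with $\xi=1/2$, over $r\le R$. The event that~\eqref{eq:susceptibility} fails contributes $O(1)$ when $c$ is small. \qed

\section{A path of smooth ensembles}\label{sec:path}

We replace a small fraction of the edges by stubs. The proof is an interpolation in the style of Franz and Leone~\cite{FL}, with the fields chosen adaptively as in Barbier and Macris~\cite{BM}. Its error term is a quadratic form without a definite sign. The point is that this form is nonnegative on the difference of two stochastically ordered laws, and changing $h$ produces such a difference. In this section, implied constants depend only on $d$, $q$ and an upper bound on $\beta$.

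\begin{lemma}\label{lem:step}
There is a constant $A$ such that the following holds. If $(t,\Lambda)$ is $(L,\eta)$-smooth and $0<\delta\le t$, then for some probability measure $\nu$ the ensemble $(t-\delta,\Lambda+\delta\nu)$ is $\big((1+A\delta)L,\ \eta+A\delta L^2(\eta+\delta)\big)$-smooth.
\end{lemma}
\begin{proof}
Write $\phi$ and $\phi_\nu$ for the limits associated with $(t,\Lambda)$ and $(t-\delta,\Lambda+\delta\nu)$. Let $k=\lfloor\delta n/2\rfloor$ and $\epsilon=\sqrt{L(\eta+\delta)}$. Given an instance $I$ and a measure $\nu$, form $I_i$ by adding to $I$ a total of $i$ edges and $2(k-i)$ stubs. Their endpoints are independent uniform vertices, and the labels are drawn from $\nu$. Loops and repeated edges are allowed here.

If $I$ is drawn from $(t-\delta,\Lambda)$, then $I_k$ and $I_0$ can be coupled with samples from our two ensembles so that they differ in $o(n)$ edges and stubs in expectation. The conditional expectations given $I$ are exponentially concentrated, as in Lemma~\ref{lem:limit}, and are equicontinuous in $(h,\nu)$. By Borel--Cantelli on a countable dense set, we can fix a deterministic sequence of instances $I$, one for each $n$, such that
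\begin{equation}\label{eq:ends}
\tfrac1n\E\log Y_{I_k}(h)\to\phi(h),\qquad\tfrac1n\E\log Y_{I_0}(h)\to\phi_\nu(h)\qquad\text{for all }h\text{ and }\nu.
\end{equation}
For an instance $I'$, let $\nu_{I',h}$ be the empirical distribution of its $n$ marginals $\P(v\in S)$ at field $h$. Pass to a subsequence along which $\nu_{I,0}$ converges, and let $\nu$ be the limit. Below, $h$ lies in a bounded interval and $n$ is large.

\medskip\noindent\emph{Stability of the marginals.}
Consider any system whose log-weights differ from those of $I$ by $O(\delta n)$. By~\eqref{eq:ends} and smoothness, its convex function $u(h)=\frac1n\log(Y(h)/Y(0))-mh$ is at most $Lh^2+O(\eta+\delta)$. Since $u(h)+u(-h)\ge0$, the same bound holds for $|u(h)|$. Taking difference quotients with step $|h|+\epsilon/L$ gives
\begin{equation}\label{eq:mean}
\tfrac1n\E|S|=m+u'(h)=m+O(L|h|+\epsilon).
\end{equation}

Let $I'$ be obtained from $I$ by adding at most $2k$ edges and stubs. Each of these changes the conditional log-odds at an endpoint by at most $\beta$. Let $I^\pm$ be $I$ with an extra field $\pm\beta$ at each such endpoint, counted with multiplicity. By Holley's criterion, the marginals of both $I$ and $I'$ lie between those of $I^-$ and $I^+$. Applying~\eqref{eq:mean} to $I^\pm$ at $h=0$ shows that $\nu_{I',0}$ is within Wasserstein distance $O(\epsilon)$ of $\nu$.

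Write the tail function $x\mapsto(\nu_{I',h}-\nu)((x,1])$ as $R_1+R_2$, where $R_1$ comes from $\nu_{I',h}-\nu_{I',0}$ and $R_2$ from $\nu_{I',0}-\nu$. Marginals increase with $h$, so $R_1$ has constant sign. By~\eqref{eq:mean} and the previous paragraph,
\begin{equation}\label{eq:tails}
\|R_1\|_1=O(L|h|+\epsilon),\qquad\|R_2\|_1=O(\epsilon).
\end{equation}

\medskip\noindent\emph{One edge against two stubs.}
Define $Q(\nu_1,\nu_2)=\iint\log\psi\,\mathrm d\nu_1\mathrm d\nu_2$. The instances $I_i$ and $I_{i+1}$ arise from a common instance $I'$ by adding two stubs and one edge respectively. Condition on $I'$, and put $\nu'=\nu_{I',h}$.

Since $\psi$ is affine in each variable, the expected increments of $\log Y(h)$ are $2Q(\nu',\nu)$ and $Q(\nu',\nu')$, up to a constant times the average absolute covariance of two spins. By FKG, this average equals $\Var(|S|)/n^2$. Since $\Var(|S|)=\partial_h\E|S|$, its integral over $h$ is at most $1/n$.

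The difference of the main terms is $Q(\nu,\nu)-Q(\nu'-\nu,\nu'-\nu)$. Integration by parts gives
\[
Q(\nu'-\nu,\nu'-\nu)=\iint\partial_x\partial_y\log\psi(x,y)\,(R_1+R_2)(x)\,(R_1+R_2)(y)\,\mathrm dx\,\mathrm dy.
\]
The kernel equals $\frac{a(q+a)}{(q-1)\psi^2}$, which is positive and bounded. In particular, the term in $R_1(x)R_1(y)$ is nonnegative. By~\eqref{eq:tails}, the integral lies between $-O(\epsilon(L|h|+\epsilon))$ and $O((L|h|+\epsilon)^2)$.

Sum over $i$, integrate over an arbitrary bounded interval of $h$, and let $n\to\infty$. The covariance terms vanish. By~\eqref{eq:ends} and continuity in $h$, we obtain for every $h$ that
\[
-O\big(\delta(L|h|+\epsilon)^2\big)\le\phi_\nu(h)-\phi(h)-\tfrac\delta2Q(\nu,\nu)\le O\big(\delta\epsilon(L|h|+\epsilon)\big).
\]
Using the upper bound at $h$ and the lower bound at $0$,
\[
\phi_\nu(h)-\phi_\nu(0)\le mh+Lh^2+\eta+O(\delta\epsilon L|h|+\delta\epsilon^2).
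\]
The lemma follows from $\epsilon L|h|\le Lh^2+L\epsilon^2$ and $L\epsilon^2=L^2(\eta+\delta)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:path}]
Choose $\delta$ with $d/\delta$ an integer, and apply Lemma~\ref{lem:step} that many times, starting from $(d,0)$. The first smoothness parameter stays below $L_1:=L\emm^{Ad}$. Each step multiplies $\eta+\delta$ by at most $1+A\delta L_1^2$, so the second parameter stays below $(\eta_0+\delta)\exp(AdL_1^2)$.

Let $\nu_s$ be the measure used in the step that contains $s$, with its labels rounded down to multiples of $\delta$. Rounding the labels and passing to an intermediate value of $t$ change $\phi$ by $O(\delta)$, uniformly in $h$. It remains to take $\delta$ and $\eta_0$ small.
\end{proof}

\section{Smoothness at almost every temperature}\label{sec:ae}

In this section we prove Proposition~\ref{prop:ae}. Write $\phi(a,h)$ for the limit associated with $(d,0)$. Let $m^+(a)$ and $m^-(a)$ be its right and left derivatives in $h$ at $0$, and define $\theta(a)$ by
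\[
m^+(a)=\tfrac1q+\big(1-\tfrac1q\big)\theta(a).
\]
We use the coupling $(S,F)$ of Section~\ref{sec:reduction}. An event holds \emph{overwhelmingly} if, for some $c>0$, w.h.p.\ over $G$ it fails with probability at most $\emm^{-cn}$. By (G2), w.h.p.\ $N(F)=o(n)$ for all $F$. So, by~\eqref{eq:ratio}, this notion is the same for $\pi$ and $\tilde\pi$, and $\frac1n\log Z_G\to\phi(a,0)$ in probability.

The function $\phi(a,0)$ is convex in $\log a$. Hence the set $\mathcal D$ of values of $a$ at which it is differentiable has countable complement. Given $K$, call a component of $(V,F)$ \emph{large} if it has at least $K$ vertices. Let $f_K(F)$ be the number of vertices in large components.

\begin{lemma}\label{lem:large}
Let $a\in\mathcal D$ and $\epsilon>0$. For all large $K$, overwhelmingly $|f_K(F)-\theta(a)n|\le\epsilon n$.
\end{lemma}
\begin{proof}
We use a comparison in the spirit of Newman~\cite{Newman}. Both $f=f_K/(2K)$ and $|F|-f$ are increasing in $F$. By FKG and Jensen's inequality, for every real $s$,
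\[
\E_\pi\emm^{s|F|}\ge\E_\pi\emm^{sf}\cdot\emm^{s\E_\pi(|F|-f)},\qquad\text{so}\qquad\E_\pi\emm^{s(f-\E_\pi f)}\le\E_\pi\emm^{s(|F|-\E_\pi|F|)}.
\]
The logarithm of the last expression, divided by $n$, converges in probability to
\[
\phi(a\emm^s,0)-\phi(a,0)-sa\,\partial_a\phi(a,0),
\]
which is $o(|s|)$ as $s\to0$. Put $\theta_K=\E_\pi f_K/n$. By the Chernoff bound, for every $\epsilon'>0$, overwhelmingly $|f_K-\theta_Kn|\le\epsilon'n$.

It remains to compare $m_K=\frac1q+(1-\frac1q)\theta_K$ with $m^+(a)$. By~\eqref{eq:colour}, (G2) and Hoeffding's inequality, overwhelmingly
\begin{equation}\label{eq:small}
\text{the components that are not large contribute }(n-f_K)/q\pm\epsilon'n\text{ vertices to }S.
\end{equation}
So overwhelmingly $|S|\le(m_K+2\epsilon')n$. For small $h>0$ this gives, w.h.p.,
\[
hm^+(a)\le\phi(a,h)-\phi(a,0)\le h(m_K+3\epsilon').
\]
Conversely, given $F$, all large components lie in $S$ with probability at least $q^{-n/K}$, independently of the other components. Hence, for each $h>0$, w.h.p.
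\[
\phi(a,h)-\phi(a,0)\ge h(m_K-3\epsilon')-(\log q)/K.
\]
Taking $h$ small and then $K$ large gives $m_K\le m^+(a)+4\epsilon'$.
\end{proof}

By Lemma~\ref{lem:large}, the function $\theta$ is nonnegative and nondecreasing on $\mathcal D$. Lebesgue's differentiation theorem shows that almost every $a\in\mathcal D$ satisfies
\begin{equation}\label{eq:generic}
|\theta(a')-\theta(a)|=O(|a'-a|)\quad\text{for }a'\in\mathcal D,\qquad\text{and}\qquad\frac{da}{q+a}\ne1.
\end{equation}
Fix such an $a$ for the rest of the section, and write $\theta=\theta(a)$ and $m=m^+(a)$.

\begin{lemma}\label{lem:nojump}
We have $m^-(a)=m$.
\end{lemma}
\begin{proof}
It suffices to show that, for small $\epsilon$ and large $K$, overwhelmingly all but $4\epsilon n$ vertices of the large components lie in $S$. Indeed, Lemma~\ref{lem:large} and~\eqref{eq:small} then give $|S|\ge(m-O(\epsilon))n$ overwhelmingly, so $m^-(a)\ge m-O(\epsilon)$. If $\theta=0$, the claim follows from Lemma~\ref{lem:large}. So let $0<\epsilon<\theta/4$. We use a sprinkling argument.

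Choose $a'<a$ in $\mathcal D$ with $\theta(a')\ge\theta-\epsilon$. Let $F'$ be an RC configuration at $a'$, and let $B$ contain each edge of $G$ independently with probability $s$. Given the state $\chi$ of $F'\cup B$ off an edge $e$, the probability that $e\in F'\cup B$ is at most $s$ plus the RC conditional probability of $e$ at $a'$ given $\chi$. So, for a small constant $s>0$, Holley's criterion shows that $\pi$ dominates $F'\cup B$.

Now average over $G$ and condition on $F'$. Adding an edge multiplies the partition function by at most $1+a$. So a pair outside $F'$ is an edge of $G$ with conditional odds at least $d/((1+a)n)$, whatever the other pairs are. Therefore $B\setminus F'$ dominates independent percolation on the pairs outside $F'$ with parameter $s'/n$, where $s'>0$ does not depend on $K$.

Suppose that $|F'|\le dn$ and $f_K(F')\ge(\theta-2\epsilon)n$, which holds overwhelmingly. There are at most $2^{n/K}$ unions of large components of $F'$. For large $K$, a union bound shows that the following both hold with probability $1-\emm^{-\Omega(n)}$.
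\begin{itemize}
\item Any two disjoint unions of size at least $\epsilon n/3$ are joined by an edge of $B$.
\item Any union of size at least $\epsilon n$ contains at least $s'\epsilon^2n/4$ edges of $B\setminus F'$.
\end{itemize}
By the first property, one component $C$ of $F'\cup B$ contains all but $\epsilon n$ vertices of the large components of $F'$. Together with the second property, this gives
\[
|V(C)|\ge(\theta-3\epsilon)n,\qquad|E(C)|-|V(C)|\ge s'\epsilon^2n/4-n/K=\Omega(n).
\]
The existence of such a component is an increasing event. By Markov's inequality over $G$ and the domination above, it holds overwhelmingly for $F$. Since $q>2$, equation~\eqref{eq:colour} shows that overwhelmingly this component lies in $S$. Finally, $f_K(F)\le(\theta+\epsilon)n$ by Lemma~\ref{lem:large}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ae}]
Since $\phi$ is $1$-Lipschitz in $h$, it is enough to prove $\phi(a,h)\le\phi(a,0)+mh+O(h^2)$ for small $|h|$.

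\medskip\noindent\textbf{Case 1: $\theta=0$.}
Then $m=1/q$. Put $\hat p=a/(q+a)$. If $d\hat p>1$, percolation with parameter $\hat p$ has a giant component, which contradicts Lemma~\ref{lem:large}. So $d\hat p<1$ by~\eqref{eq:generic}.

Fix a small $\epsilon>0$. By Lemma~\ref{lem:nojump}, for small $|h|$, w.h.p.\ at least half of $Y(h)$ comes from sets of size $\alpha n$ with $\alpha=1/q+u$ and $|u|\le\epsilon$. Given $|E|$, Maclaurin's inequality bounds the expectation of the product of the edge factors of such a set by $(\psi(\alpha,\alpha)+O(1/n))^{|E|}$. We also have
\[
\frac{\psi(\alpha,\alpha)}{1+a/q}=1+\frac{\hat pq^2u^2}{q-1},\qquad\binom n{\alpha n}(q-1)^{n-\alpha n}\le q^n\exp\Big(-n\frac{(1-O(\epsilon))q^2u^2}{2(q-1)}\Big).
\]
On the other hand, $c(F)\ge n-|F|$ gives $Z_G\ge q^n(1+a/q)^{|E|}$. Markov's inequality now yields
\[
\phi(a,h)-\phi(a,0)\le\frac hq+\max_u\Big(hu-\frac{(1-d\hat p-O(\epsilon))q^2u^2}{2(q-1)}\Big)=mh+O(h^2).
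\]

\medskip\noindent\textbf{Case 2: $\theta>0$.}
We compare derivatives in $a$ and in $h$. Let $\nu_h$ be the empirical distribution of the marginals on $G$ at field $h$. Let $\Gamma=\partial_a\log\psi=g/\psi$, so that
\[
\partial_x\Gamma(x,y)=\frac q{q-1}\cdot\frac{y-1/q}{\psi(x,y)^2}.
\]
Fix $\epsilon$ much smaller than $m-1/q$. By Lemma~\ref{lem:nojump}, convexity in $h$ and continuity of $\phi$, there is an open box around $(a,0)$ with the following property. For each $a'$ in the box, w.h.p.\ the mean of $\nu_h$ is within $\epsilon$ of $m$ for all $h$ in the box.

The marginals increase with $h$, and by~\eqref{eq:colour} they are at least $1/q$ at $h=0$. So $\int(1/q-y)_+\,\mathrm d\nu_h\le2\epsilon$, whereas $\int(y-1/q)_+\,\mathrm d\nu_h\ge m-1/q-\epsilon$. Hence there is a constant $b>0$ with $d\int\partial_x\Gamma(x,y)\,\mathrm d\nu_h(y)\ge b$ for all $x$. Differentiating the marginals in $h$, we see that w.h.p.
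\begin{equation}\label{eq:monotone}
h\mapsto\frac d2\iint\Gamma\,\mathrm d\nu_h\mathrm d\nu_h-b\int x\,\mathrm d\nu_h(x)\quad\text{is nondecreasing in the box.}
\end{equation}

Let $\phi_n=\frac1n\E\log Y(h)$. Then $\partial_h\phi_n=\E\int x\,\mathrm d\nu_h(x)$. Moreover,
\[
\partial_a\log Y(h)=\sum_{uv\in E}\frac{g_{uv}}{1+ag_{uv}},
\]
where $g_{uv}$ is the Gibbs expectation of $g(x_u,x_v)$ on $G-uv$. The graph $G-uv$ is independent of the event $uv\in E$, and it equals $G$ with probability $1-d/n$. Since $g$ is affine in each variable and covariances are nonnegative,
\[
\partial_a\phi_n=\frac d2\,\E\iint\Gamma\,\mathrm d\nu_h\mathrm d\nu_h+O\Big(\frac1n+\frac{\E\Var(|S|)}{n^2}\Big).
\]
The error has integral $O(1/n)$ over the box. By~\eqref{eq:monotone} and dominated convergence, every smooth $\chi\ge0$ supported in the box satisfies $\iint(\partial_a\phi_n-b\,\partial_h\phi_n)\,\partial_h\chi\le o(1)$. Letting $n\to\infty$ gives $(\partial_a-b\,\partial_h)\partial_h\phi\ge0$ in the sense of distributions.

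By mollification, for $h_1<h_2$ the difference $\phi(a+s,h_2-bs)-\phi(a+s,h_1-bs)$ is nondecreasing in $s$ within the box. So the right derivative $\partial_h^+\phi$ is nondecreasing in the direction $(1,-b)$. Together with convexity, this shows that $\partial_h^+\phi(a,h)$ lies between $m$ and $m^+(a+h/b)$ for small $|h|$. By~\eqref{eq:generic}, it equals $m+O(|h|)$ for all but countably many such $h$. Integrating in $h$ completes the proof.
\end{proof}

\appendix

\section{Proof of the graph properties}\label{app:graph}

\begin{proof}[Proof of Lemma~\ref{lem:graph}]
The expected number of $s$-vertex subtrees is $\binom nss^{s-2}(d/n)^{s-1}\le n\emm^sd^{s-1}$. Markov's inequality and the concentration of $|E|$ give (G1).

The graph converges locally in probability to a Poisson Galton--Watson tree, and each moment of $P_K(v)$ is bounded in $n$. This gives (G2).

By Bernstein's inequality, a given set violates (G3) with probability at most $\emm^{-n}$ when $d$ is large. There are $2^n$ sets.

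For (G4), condition on the presence of a spanning tree on a set $U$ of size $s\le n/200$. The number of edges leaving $U$ is binomial with mean at least $0.995ds$. The number of further edges inside $U$ is binomial with mean at most $ds/400$. So $U$ violates (G4) with conditional probability $\emm^{-\Omega(ds)}$. For large $d$, we have $\sum_{s\ge\log n}n\emm^sd^{s-1}\emm^{-\Omega(ds)}=o(1)$.
\end{proof}

\section{Remaining proofs for Theorems~\ref{thm:one} and~\ref{thm:two}}\label{app:rest}

\begin{proof}[Proof of Lemma~\ref{lem:cycles}]
Consider the joint law of $G$ and $F\sim\pi_G$, and let $p_j=\P(N(F)=j)$. Each pair of vertices has one of three states: in $F$, in $E\setminus F$, or not in $E$. For a component $C$ of $(V,F)$ that contains a cycle, let $\ell(C)$ be the number of its edges that are not bridges. Group these components by the value of $\lfloor\log_2\ell(C)\rfloor$. There are at most $B=\lceil2\log_2n\rceil$ groups.

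A \emph{switch} chooses an ordered pair of distinct components $C,C'$ in the same group, and oriented non-bridge edges $uv$ in $C$ and $u'v'$ in $C'$. It exchanges the states of $uv$ and $uu'$, and also the states of $u'v'$ and $vv'$. We give it weight $1/(4\ell(C)\ell(C'))$.

Since $C-uv$ and $C'-u'v'$ are connected, the switch merges $C$ and $C'$ into one component $C''$, in which neither new edge is a bridge. Contracting $C'-u'v'$ in $C''$ gives $C$ with $uv$ subdivided, and symmetrically for $C'$. So $\ell(C'')=\ell(C)+\ell(C')$. Both $N(F)$ and $c(F)$ drop by one, while $|E|$ and $|F|$ are unchanged.

Adding an edge to a graph multiplies its partition function by a factor between $1+a/q$ and $1+a$. A switch moves at most two edges of $G$, so it multiplies $Z_G$ by at most $q^2$. Thus the resulting pair $(G,F)$ has at least $q^{-3}$ times the probability of the original pair.

If $N(F)=j\ge2B$, the total weight of the switches out of $(G,F)$ is at least $j^2/B-j\ge j^2/(2B)$. Conversely, a switch is determined by its result and the two oriented new edges. For each $C''$ there are at most $4\ell(C'')^2$ choices of these edges. Each such switch has weight at most $9/(8\ell(C'')^2)$, because $\ell(C)$ and $\ell(C')$ are within a factor $2$. So the total weight of the switches into a pair with $N=j-1$ is at most $9j/2$. Double counting gives
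\[
p_j\le\frac{9q^3B}j\,p_{j-1}\qquad\text{for }j\ge2B.
\]
Hence $p_{2B+i}\le(9q^3B)^i/i!$, and $\E q^{N}\le q^{2B}(1+\emm^{9q^4B})=n^{O(1)}$. Markov's inequality over $G$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:anneal}]
For $k\le n$, let $\mathcal C$ be the family of connected sets of $G$ with at most $k$ vertices. By (G1), $|\mathcal C|\le n^3\emm^{O(k)}$, and $\mathcal C$ can be listed in time $\poly(n,|\mathcal C|)$. Let $\rho=\rho_i$. Consider the chain $P$ that picks $C\in\mathcal C$ uniformly and moves from $S$ to $S\triangle C$ with probability $\frac12\min(1,\rho(S\triangle C)/\rho(S))$. Its Dirichlet form is
\[
\mathcal E(f)=\frac1{4|\mathcal C|}\sum_{S}\sum_{C\in\mathcal C}\min\big(\rho(S),\rho(S\triangle C)\big)\big(f(S)-f(S\triangle C)\big)^2.
\]

Let $f$ take values in $[0,1]$. Under $\Pi$, condition on $S\cap T$, $S\cup T$ and $\Phi$. The clusters are then assigned to $S$ or $T$ by independent fair coins, and $f(S)-f(T)$ has mean zero. Apply the Poincar\'e inequality on this cube when $D\le k$. Using tameness and the symmetry between $S$ and $T$, we get
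\[
2\Var_\rho f\le\sum_S\sum_{C\in\mathcal C}\Pi(S,C)\big(f(S)-f(S\triangle C)\big)^2+2M\emm^{-ck},
\]
where $\Pi(S,C)$ is the probability that the first set is $S$ and that $C$ is a cluster.

By swap invariance, $\Pi(S,C)=\Pi(S\triangle C,C)\le\min(\Pi(S),\Pi(S\triangle C))$, where $\Pi(S)$ denotes the marginal. The sets with $\Pi(S)>2\rho(S)$ have total $\Pi$-mass at most $2M\emm^{-cn}$. There are at most $n$ clusters, so the terms involving these sets contribute at most $4nM\emm^{-cn}$. Therefore
\begin{equation}\label{eq:poincare}
\Var_\rho f\le4|\mathcal C|\,\mathcal E(f)+3nM\emm^{-ck}.
\end{equation}

Start the chain from $\rho_{i-1}$, and let $f_\tau$ be its density with respect to $\rho$ after $\tau$ steps. Then $0\le f_\tau\le M$. Since $P$ is reversible with spectrum in $[0,1]$, we have $\mathcal E(f_\tau)\le M^2/\tau$. By~\eqref{eq:poincare}, the TV-distance from $\rho$ is at most $M(4|\mathcal C|/\tau+3nM\emm^{-ck})^{1/2}$. This is at most $\epsilon/r$ for suitable $k=O(\log(nM/\epsilon))$ and $\tau=\poly(n,M,1/\epsilon)$. If this $k$ exceeds $n$, exhaustive enumeration is fast enough. Running the chains in turn therefore samples any $\rho_i$ within TV-distance $\epsilon$.

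Let $W_i$ be the weights of $\rho_i$. The ratio of consecutive partition functions is $\E_{\rho_i}[W_{i-1}/W_i]$, and this random variable is at most $M$ times its mean. So polynomially many samples estimate all the ratios to the required accuracy.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:limit}]
Adding an edge or a stub changes $\log Y(h)$ by at most $\beta$, and $\log Y(h)$ is Lipschitz in each label. Conditioning on the numbers of edges and stubs and applying Azuma's inequality gives exponential concentration. The same bounds show that $\frac1n\E\log Y(h)$ is equicontinuous on the weakly compact set of ensembles. It is also $1$-Lipschitz in $h$. So it remains to prove pointwise convergence.

We use the identity of Hazan and Jaakkola~\cite{HJ} and its concave relaxation by Liu and Yin~\cite{LY}, both of which we derive here. Order the vertices by independent uniform ranks, and condition on the instance and the ranks. Let $(\xi_v)$ be independent standard logistic variables, so that $\E\max(y,z+\xi_v)=\log(\emm^y+\emm^z)$. Call a random vector $x$ \emph{adapted} if each $x_v$ is a function of the $\xi_u$ with $u$ no later than $v$. Backward induction gives
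\[
\log Y(h)=\log W(\emptyset)+\max_x\E\Big[J\sum_{uv}\min(x_u,x_v)+\sum_v(h_v+h+\xi_v)x_v\Big],
\]
where $uv$ runs over the edges and $x$ over adapted $\{0,1\}$-valued vectors. The maximum is the same over adapted $[0,1]$-valued vectors, because the objective at $x$ is the average of its values at $(\one\{x_v>s\})_v$ for $s\in[0,1]$.

The relaxed problem maximises a concave function over a convex subset of $L^2$ of diameter $\sqrt n$. Let $\Delta_v$ be one plus the number of edges and stubs at $v$. The supergradients have squared norm $O(\sum_v\Delta_v^2)$. Run $R$ steps of projected supergradient ascent from $0$ with step size $R^{-1/2}$, splitting ties in the minima equally. By the standard regret bound, the average objective value of the iterates is within $O(R^{-1/2}\sum_v\Delta_v^2)$ of the maximum.

The projection acts on each coordinate by taking a conditional expectation and then clipping to $[0,1]$. By induction, the $i$th iterate at $v$ depends only on the ball of radius $i$ around $v$, with its stubs, ranks and variables $\xi_u$. So $\log Y(h)$ is within $O(R^{-1/2}\sum_v\Delta_v^2)$ of a sum, over $v$, of a fixed function of the marked $(R+1)$-ball around $v$, and this function is $O(\Delta_v)$.

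The marked ball converges in total variation to that of a marked Poisson tree, and $\E\Delta_v^2=O(1)$. Hence the upper and lower limits of $\frac1n\E\log Y(h)$ differ by $O(R^{-1/2})$. Since $R$ is arbitrary, they are equal.
\end{proof}

\end{document}
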